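\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{problem}[theorem]{Problem}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\Irr}{Irr}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PGL}{PGL}
\newcommand{\id}{\mathrm{id}}
\newcommand{\actson}{\curvearrowright}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\def\C{{\mathbb C}}
\def\N{{\mathbb N}}
\def\Z{{\mathbb Z}}
\def\F{{\mathbb F}}
\def\T{{\mathbb T}}

\title{The Borel complexity of unitary duals}
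\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the unitary dual of the free group $\F_2$ is not Borel reducible to the dual of any amenable group, nor to that of any separable exact $C^*$-algebra. We also construct a strictly increasing $\omega_1$-chain of duals of simple separable exact $C^*$-algebras. This gives a negative answer to a problem of Dixmier from 1967, in its Borel reducibility form. In the other direction, the dual of every countable group containing $\F_2$ has maximal complexity. Consequently there are exactly two non-smooth duals of countable linear groups up to Borel bireducibility, and amenability decides which one occurs.
\end{abstract}

\maketitle

\section{Introduction}

A basic task of representation theory is to classify the irreducible representations of a group or a $C^*$-algebra up to unitary equivalence, that is, to describe its \emph{dual}. Mackey \cite{mackey57} proposed to measure the difficulty of this task by the Borel structure of the dual, and the theory of Borel reducibility grew out of his proposal. By Glimm's theorem \cite{glimm}, the dual of a separable $C^*$-algebra is smooth exactly when the algebra is of type I. For a countable group this means that the group is virtually abelian \cite{thoma}. It is then natural to ask whether any distinctions remain beyond type I.

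\begin{problem}[Dixmier, 1967; see \cite{elliott,farah}]\label{pr.dixmier}
Do all simple separable $C^*$-algebras that are not of type I have the same dual, up to Borel isomorphism?
\end{problem}

As in \cite{farah,thomas}, we only admit maps between duals that are induced by Borel maps between spaces of representations. Write $\approx_A$ for unitary equivalence of irreducible representations of $A$. The question is then whether the non-smooth relations $\approx_A$ are all Borel bireducible. For the corresponding question about groups see Effros \cite{effros} and Thomas \cite{thomas}.

The earlier results known to us all find the same behaviour throughout the non-type I case. Elliott \cite{elliott} answered Problem \ref{pr.dixmier} positively for AF algebras. Thomas \cite{thomas} showed that all countable amenable groups that are not of type I have Borel isomorphic duals. By work of Hjorth \cite{hjorth}, Kerr, Li and Pichot \cite{klp}, and Farah \cite{farah}, no non-smooth dual is classifiable by countable structures. Thomas nevertheless conjectured that the dual of $\F_2$ is more complicated than the dual of an amenable group.

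For probability measure preserving (p.m.p.) actions, a separation of this kind is known. Epstein and T\"ornquist \cite{et} proved that conjugacy, orbit equivalence and von Neumann equivalence of free weakly mixing actions are not Borel when the group has a non-abelian free normal subgroup. Gardella and Lupini \cite{gl} extended this to all non-amenable groups. For amenable groups the last two relations have a single class, so their complexity detects amenability. As pointed out in \cite{et}, representations behave differently, because unitary equivalence is Borel for every countable group \cite{ht}. We show that its complexity still separates free groups from amenable ones.

\begin{theorem}\label{t.intro1}
Let $\Gamma$ be a countable group containing $\F_2$.
\begin{enumerate}
\item For every separable $C^*$-algebra $A$, the relation $\approx_A$ is Borel reducible to $\approx_\Gamma$.
\item If $\Lambda$ is a countable amenable group, then $\approx_\Gamma$ is not Borel reducible to $\approx_\Lambda$.
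\end{enumerate}
\end{theorem}

For free groups, part (1) is in \cite{thomas}. Together with the theorems of Thoma and Thomas, Theorem \ref{t.intro1} gives the following corollary. By the Tits alternative it covers all countable linear groups.

\begin{corollary}\label{c.intro}
Among countable groups that are amenable or contain $\F_2$, there are exactly two non-smooth duals up to Borel bireducibility. The smaller one belongs to the amenable groups that are not virtually abelian, and the larger one to the groups containing $\F_2$.
\end{corollary}

For $C^*$-algebras there are many more possibilities, and the answer to Problem \ref{pr.dixmier} is negative.

\begin{theorem}\label{t.intro2}
There are simple, separable, unital, exact $C^*$-algebras $A_\alpha$, $\alpha<\omega_1$, with $A_0$ the CAR algebra, such that $\approx_{A_\alpha}$ is Borel reducible to $\approx_{A_\beta}$ if and only if $\alpha\leq\beta$.
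\end{theorem}

No exact algebra reaches the top of the hierarchy.

\begin{theorem}\label{t.intro3}
If $A$ is a separable exact $C^*$-algebra, then neither $\approx_{\F_2}$ nor the universal countable Borel equivalence relation $E_\infty$ is Borel reducible to $\approx_A$.
\end{theorem}

For example, the tempered dual of $\F_2$ is strictly simpler than its full dual. All our non-reducibility statements also hold for the countable-to-1 reductions of \cite{et}.

\medskip

We distinguish duals by asking which p.m.p.\ actions admit non-trivial Borel homomorphisms into them. Given such a homomorphism, every completely positive map on $A$ that is close to the identity produces a unitary representation of the acting group with an almost invariant vector. The representation lives on the standard form of the commutant of a Stinespring dilation. Relative property (T) can then be played against approximation properties of $A$.

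This opposition goes back to Connes and Jones \cite{cj} and Popa \cite{popa}, who use it for finite von Neumann algebras. Here it has to work with no trace and no map between algebras. The use of rigid p.m.p.\ actions to obstruct Borel reductions is well established, see \cite{ak}. Theorem \ref{t.intro3} draws on the connection between exactness and coarse geometry \cite{ozawa} and on Gromov's expander obstruction \cite{gromov}.

\medskip

In \S2 we fix terminology and state the results in full. The main rigidity argument is in \S3, and \S4 constructs the groups and algebras to which it is applied. Exact algebras are treated in \S5 and groups containing $\F_2$ in \S6. The theorems above are deduced in \S7.

\section{Preliminaries and statement of results}

\subsection{Duals}
Groups denoted $\Gamma,\Lambda,\Delta$ are countable and discrete. All $C^*$-algebras, subalgebras and representations are unital. This loses nothing, since adjoining a unit adds one point to the dual and preserves exactness. The algebras $A$ and $B$ are always separable. Tensor products of $C^*$-algebras are minimal, and u.c.p.\ means unital completely positive. Our reference for nuclearity and exactness is \cite{bo}.

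Let $\Irr(A)$ be the standard Borel space of irreducible representations of $A$ on one of the spaces $\C^n$ or $\ell^2$, and let $\approx_A$ be unitary equivalence on it. We write $\approx_\Gamma$ for $\approx_{C^*(\Gamma)}$. Every $A$ is a quotient of $C^*(\F_\infty)$, and representations of $A$ can be tensored with a fixed irreducible representation of $B$. Hence
\begin{equation}\label{eq.easy}
\approx_A\ \leq_B\ \approx_{\F_\infty}\qquad\text{and}\qquad \approx_A\ \leq_B\ \approx_{A\otimes B},
\end{equation}
where $\leq_B$ denotes Borel reducibility.

\subsection{Borel reducibility}
A \emph{homomorphism} from an equivalence relation $E$ to an equivalence relation $F$ is a map sending $E$-equivalent points to $F$-equivalent points. Thus $E\leq_B F$ means that some Borel homomorphism is injective on classes. Following \cite{et}, we write $E\leq_B^\N F$ if some Borel homomorphism is countable-to-1 on classes. Both relations are transitive.

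A p.m.p.\ action $\Gamma\actson(X,\mu)$ is \emph{$F$-ergodic} if every Borel homomorphism from its orbit equivalence relation to $F$, defined on an invariant conull Borel set, maps a conull set into one $F$-class. If $\mu$ is non-atomic, no such homomorphism can then be countable-to-1.

\subsection{Rank and depth}
Let $B\subseteq A$ be a $C^*$-subalgebra. A map $\Theta:A\to A$ has \emph{finite rank over $B$} if
$$
\Theta(a)=\sum_{j=1}^k\theta_j(a)a_j
$$
for some $a_j\in A$ and some completely bounded maps $\theta_j:A\to B$.

\begin{definition}\label{d.rank}
Only $\C$ has \emph{rank $\leq 0$}. For $0<\alpha<\omega_1$, the algebra $A$ has \emph{rank $\leq\alpha$} if for every finite $T\subseteq A$ and $\varepsilon>0$ there are
\begin{itemize}
\item an ordinal $\beta<\alpha$ and a subalgebra $B\subseteq A$ of rank $\leq\beta$,
\item a u.c.p.\ map $\Phi:A\to A$ with $\|\Phi(a)-a\|<\varepsilon$ for $a\in T$,
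\item a map $\Theta$ of finite rank over $B$ with $\|\Phi-\Theta\|_{\rm cb}<\varepsilon$.
\end{itemize}
We say that $A$ has \emph{countable rank} if it has rank $\leq\alpha$ for some $\alpha<\omega_1$.
\end{definition}

Nuclear algebras have rank $\leq1$.

A pair $\Delta\leq\Lambda$ has \emph{relative property (T)} if for every $\varepsilon>0$ there are a finite $S\subseteq\Lambda$ and $\delta>0$ with the following property: in any unitary representation of $\Lambda$, a unit vector moved less than $\delta$ by each element of $S$ is moved less than $\varepsilon$ by each element of $\Delta$. This agrees with the usual definition \cite{jolissaint}. The case $\Delta=\Lambda$ is property (T).

\begin{definition}
A group has \emph{depth $\geq0$} if it is infinite. For $\alpha>0$, a group $\Lambda$ has \emph{depth $\geq\alpha$} if for each $\beta<\alpha$ it has a subgroup $\Delta$ of depth $\geq\beta$ such that $\Delta\leq\Lambda$ has relative property (T).
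\end{definition}

The results of the introduction rest on the next three theorems.

\begin{theorem}\label{t.rank}
Let $A$ have rank $\leq\alpha$. The following actions are $\approx_A$-ergodic:
\begin{enumerate}
\item every ergodic p.m.p.\ action of a group with property (T);
\item every mixing p.m.p.\ action of a group of depth $\geq\alpha+1$.
\end{enumerate}
\end{theorem}

\begin{theorem}\label{t.exact}
Let $A$ be exact, and let $\Gamma$ be a finitely generated group whose Cayley graph contains an expander sequence as subgraphs. Then every mixing p.m.p.\ action of $\Gamma$ is $\approx_A$-ergodic.
\end{theorem}

Groups as in Theorem \ref{t.exact} exist by a theorem of Osajda \cite{osajda}.

\begin{theorem}\label{t.functor}
Let $\Gamma$ contain $\F_2$. There are a separable Hilbert space $H_0$ and a Borel map assigning to each unitary representation $(\pi,H_\pi)$ of $\F_\infty$ a unitary representation $\tilde\pi$ of $\Gamma$ on $H_0\otimes H_\pi$, such that the intertwiners from $\tilde\pi$ to $\tilde\pi'$ are exactly the operators $1\otimes t$ with $t$ an intertwiner from $\pi$ to $\pi'$.
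\end{theorem}

\subsection{Standard forms}
We recall some facts from \cite{haagerup75}. Let $N$ be a von Neumann algebra on a Hilbert space $\mathcal K$. For a unit vector $\xi\in\mathcal K$, let $\omega_\xi$ be the vector state on $N$, and let $\xi_+$ be the unique vector in the positive cone of $L^2(N)$ that implements it. Then
$$
\ip{\xi_+}{\eta_+}\geq0\qquad\text{and}\qquad\|\xi_+-\eta_+\|^2\leq\|\omega_\xi-\omega_\eta\|.
$$
A group action on $N$ has a canonical implementation by a unitary representation on $L^2(N)$. If a unitary $U$ normalizes $N$ and $v$ is the canonical implementation of $\Ad U$, then $v\xi_+=(U\xi)_+$.

The next lemma is a form of the classical estimates for the Bures distance \cite{bures}.

\begin{lemma}\label{l.bures}
Let $\Pi$ be a representation of a $C^*$-algebra $C$ on $\mathcal K$, and let $N=\Pi(C)'$. For unit vectors $\xi,\eta\in\mathcal K$ put
$c=\sup\{|\ip{\Pi(w)\xi}{\eta}|:w\in C,\ \|w\|\leq1\}$. Then
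$$
1-\sqrt{1-c^2}\ \leq\ \ip{\xi_+}{\eta_+}\ \leq\ c.
$$
\end{lemma}

\begin{proof}
By Kaplansky's density theorem, $c$ is the supremum of $|\ip{b\xi}{\eta}|$ over contractions $b\in N'$. The maps $y\xi\mapsto y\xi_+$ and $y\eta\mapsto y\eta_+$, $y\in N$, define $N$-linear partial isometries $v_1,v_2:\mathcal K\to L^2(N)$. Taking $b=v_2^*v_1$ gives the upper bound.

If $b\in N'$ is a contraction, the unit vectors $b\xi\oplus(1-b^*b)^{1/2}\xi$ and $\eta\oplus0$ implement $\omega_\xi$ and $\omega_\eta$. Therefore
$$
2-2\ip{\xi_+}{\eta_+}\leq\|\omega_\xi-\omega_\eta\|\leq2\sqrt{1-|\ip{b\xi}{\eta}|^2},
$$
which gives the lower bound.
\end{proof}

\section{The commutants attached to a Borel homomorphism}

Fix an ergodic p.m.p.\ action $\Gamma\actson(X,\mu)$ and a Borel homomorphism $x\mapsto\pi_x$ from its orbit equivalence relation to $\approx_A$. After discarding an invariant null set, all $\pi_x$ act on the same space $H$. We call the homomorphism \emph{trivial} if almost all $\pi_x$ lie in one class.

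\subsection{Locating subgroups}\label{s.locate}
For $g\in\Gamma$ and $x\in X$ there is a unitary $c(g,x)$ with $\Ad c(g,x)\circ\pi_x=\pi_{gx}$. It is unique up to a scalar. We normalize it by making its first non-zero matrix entry positive, in a fixed enumeration. Then $c$ has Borel graph, so it is Borel. Moreover $c(g,hx)c(h,x)\in\T\, c(gh,x)$.

On $\mathcal H=L^2(X,H\otimes\ell^2)$ define
$$
(\pi(a)\xi)(x)=(\pi_x(a)\otimes1)\xi(x),\qquad (U_g\xi)(gx)=(c(g,x)\otimes1)\xi(x).
$$
Let $D$ be the $C^*$-algebra generated by $L^\infty(X)$ and the compact operators on the factor $\ell^2$. It is nuclear and commutes with $\pi(A)$, so $\Pi(d\otimes a)=d\pi(a)$ defines a representation of $D\otimes A$. The unitaries $U_g$ commute with $\pi(A)$ and normalize $D$, and
\begin{equation}\label{eq.proj}
U_gU_hU_{gh}^*\in L^\infty(X).
\end{equation}

For a subalgebra $B\subseteq A$ put
$$
N_B=\Pi(D\otimes B)'.
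$$
This algebra consists of the decomposable operators $x\mapsto y_x\otimes1$ with $y_x\in\pi_x(B)'$ almost everywhere. Because of the factor $\ell^2$, each normal state on $N_B$ is a vector state. By \eqref{eq.proj}, $g\mapsto\Ad U_g$ is an action of $\Gamma$ on $N_B$.

\begin{definition}
A subgroup $\Lambda\leq\Gamma$ is \emph{located in $B$} if $N_B$ has a $\Lambda$-invariant normal state.
\end{definition}

\begin{lemma}\label{l.ends}
The group $\Gamma$ is located in $A$. If a subgroup that acts ergodically on $X$ is located in $\C$, then the homomorphism is trivial.
\end{lemma}

\begin{proof}
By irreducibility $N_A=L^\infty(X)$, and $\mu$ gives an invariant normal state.

A $\Lambda$-invariant normal state on $N_\C$ is given by a field of positive trace class operators $r_x$ on $H$ with $r_{gx}=c(g,x)r_xc(g,x)^*$ almost everywhere, for $g\in\Lambda$. The functional $a\mapsto\Tr(r_x\pi_x(a))$ is then a $\Lambda$-invariant function of $x$. If $\Lambda$ is ergodic, it equals a fixed state $\psi$ almost everywhere. The GNS representation of $\psi$ is a multiple of $\pi_x$ for almost every $x$, so these $\pi_x$ are equivalent.
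\end{proof}

\subsection{Lowering the rank}

\begin{lemma}\label{l.step}
Let $\Delta\leq\Lambda\leq\Gamma$, where $\Delta\leq\Lambda$ has relative property (T). Suppose that $\Lambda$ is located in a subalgebra $B\subseteq A$ of rank $\leq\alpha$, with $\alpha>0$. Then $\Delta$ is located in a subalgebra of rank $\leq\beta$ for some $\beta<\alpha$.
\end{lemma}

\begin{proof}
Choose a finite $S\subseteq\Lambda$ and $0<\delta<1$ such that, for every unitary representation $v$ of $\Lambda$ and every unit vector $\eta$,
\begin{equation}\label{eq.T}
\min_{s\in S}\operatorname{Re}\ip{v_s\eta}{\eta}\geq1-\sqrt{2\delta}
\quad\Longrightarrow\quad
\inf_{h\in\Delta}\operatorname{Re}\ip{v_h\eta}{\eta}>\tfrac12.
\end{equation}

\emph{Step 1: choosing an approximation.}
Let $\xi\in\mathcal H$ implement a $\Lambda$-invariant state on $N_B$. For $s\in S$ the vectors $\xi$ and $U_s\xi$ give the same state on $N_B$. By Lemma \ref{l.bures} there are contractions $w_s$ in the algebraic tensor product of $D$ and $B$ with $|\ip{\Pi(w_s)\xi}{U_s\xi}|>1-\delta$.

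The $w_s$ involve only finitely many elements of $B$. So Definition \ref{d.rank} provides a u.c.p.\ map $\Phi:B\to B$ with
\begin{equation}\label{eq.close}
|\ip{\Pi((\id\otimes\Phi)(w_s))\xi}{U_s\xi}|>1-\delta\qquad(s\in S),
\end{equation}
together with a subalgebra $B_0\subseteq B$ of rank $\leq\beta$ for some $\beta<\alpha$, and a map $\Theta=\sum_{j=1}^k\theta_j(\cdot)a_j$ of finite rank over $B_0$ with $\|\Phi-\Theta\|_{\rm cb}<1/4$. After rescaling the $a_j$ we may assume that $\|\theta_j\|_{\rm cb}\leq1$.

\emph{Step 2: applying relative property (T).}
Let $\pi(\Phi(a))=V^*\hat\pi(a)V$ be the minimal Stinespring dilation, where $V:\mathcal H\to\mathcal K$ is an isometry. By commutant lifting \cite[Theorem 1.3.1]{arveson}, there is a unital $*$-homomorphism $y\mapsto\hat y$ from $\pi(B)'$ to $\hat\pi(B)'$ with $\hat yV=Vy$. Define a representation of $D\otimes B$ by $\hat\Pi(d\otimes a)=\hat d\,\hat\pi(a)$, and let $\hat N=\hat\Pi(D\otimes B)'$. Then
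$$
V^*\hat\Pi(w)V=\Pi((\id\otimes\Phi)(w)).
$$
The unitaries $\hat U_g$ normalize $\hat N$, and by \eqref{eq.proj} they define an action of $\Gamma$ on $\hat N$. Let $v$ be its canonical implementation on $L^2(\hat N)$, and put $\eta=(V\xi)_+$. Then $v_g\eta=(VU_g\xi)_+$.

By \eqref{eq.close} and the lower bound in Lemma \ref{l.bures}, the hypothesis of \eqref{eq.T} holds. The conclusion of \eqref{eq.T} and the upper bound in Lemma \ref{l.bures} now give, for every $h\in\Delta$, a contraction $z_h\in D\otimes B$ with
\begin{equation}\label{eq.far}
|\ip{\Pi((\id\otimes\Phi)(z_h))\xi}{U_h\xi}|>\tfrac12.
\end{equation}

\emph{Step 3: finding the invariant state.}
Replacing $\Phi$ by $\Theta$ in \eqref{eq.far} gives
$$
\sum_{j=1}^k\big|\ip{\Pi((\id\otimes\theta_j)(z_h))\,\pi(a_j)\xi}{U_h\xi}\big|>\tfrac14.
$$
Each $(\id\otimes\theta_j)(z_h)$ is a contraction in $D\otimes B_0$. Discard the indices with $\pi(a_j)\xi=0$, and let $\xi_j=\pi(a_j)\xi/\|\pi(a_j)\xi\|$.

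Now take cone vectors in $L^2(N_{B_0})$. By Lemma \ref{l.bures}, and since cone vectors have non-negative inner products, there is $\kappa>0$ such that
$$
\Big\langle\sum_j(\xi_j)_+,\,(U_h\xi)_+\Big\rangle\geq\kappa\qquad\text{for all }h\in\Delta.
$$
Hence the closed convex hull of the $\Delta$-orbit of $\xi_+$ does not contain $0$. Its element of least norm is a non-zero $\Delta$-invariant vector, which defines a $\Delta$-invariant normal state on $N_{B_0}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t.rank}]
Fix a Borel homomorphism. By Lemma \ref{l.ends}, $\Gamma$ is located in $A$.

(1) Let $\beta$ be least such that $\Gamma$ is located in a subalgebra of rank $\leq\beta$. Lemma \ref{l.step} with $\Delta=\Lambda=\Gamma$ shows that $\beta=0$. By Lemma \ref{l.ends} the homomorphism is trivial.

(2) Let $\beta$ be least such that some subgroup $\Lambda$ of depth $\geq\beta+1$ is located in a subalgebra of rank $\leq\beta$. Suppose $\beta>0$. Choose $\Delta\leq\Lambda$ of depth $\geq\beta$ with relative property (T). By Lemma \ref{l.step}, $\Delta$ is located in a subalgebra of rank $\leq\gamma$ for some $\gamma<\beta$. Since $\Delta$ has depth $\geq\gamma+1$, this contradicts minimality.

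So an infinite subgroup is located in $\C$. It is ergodic because the action is mixing, and Lemma \ref{l.ends} applies.
\end{proof}

\section{Groups of large depth with crossed products of countable rank}

\subsection{The algebras $A(\Gamma)$}
Let $\Gamma$ be infinite. The wreath product $W=(\Z/2\Z)\wr\Gamma$ acts on $2^\Gamma$ by shifting and by changing finitely many coordinates. Put
$$
A(\Gamma)=C(2^\Gamma)\rtimes_rW\ \cong\ \Big(\bigotimes_\Gamma M_2(\C)\Big)\rtimes_r\Gamma.
$$
We give $2^\Gamma$ the uniform product measure. The Bernoulli shift $\Gamma\actson2^\Gamma$ is mixing.

\begin{lemma}\label{l.host}
The algebra $A(\Gamma)$ is simple. There is an invariant conull Borel subset of $2^\Gamma$ on which the orbit equivalence relation $E_\Gamma$ of the Bernoulli shift satisfies $E_\Gamma\leq_B^\N\ \approx_{A(\Gamma)}$.
\end{lemma}

\begin{proof}
For $g\neq1$, the points $x$ and $gx$ almost surely differ in infinitely many coordinates. So the set $X_0$ of points with trivial $W$-stabilizer is conull, and hence dense. The $W$-action is thus topologically free. It is also minimal, so $A(\Gamma)$ is simple \cite{as}.

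For $x\in X_0$, let $\pi_x$ be the representation on $\ell^2(W)$ in which $W$ acts by left translation and $\pi_x(f)\delta_w=f(wx)\delta_w$ for $f\in C(2^\Gamma)$. Since $\pi_x(C(2^\Gamma))''=\ell^\infty(W)$, it is irreducible. The atoms of its spectral measure on $2^\Gamma$ form the orbit $Wx$, and right translations intertwine $\pi_x$ with the $\pi_{wx}$. Hence $\pi_x$ and $\pi_y$ are equivalent exactly when $Wx=Wy$. As $W$ is countable, $x\mapsto\pi_x$ is the required map.
\end{proof}

\subsection{A class of groups}
Let $\mathscr G$ be the smallest class of countable groups that contains the trivial group and satisfies:
\begin{enumerate}
\item[(a)] the union of an increasing sequence of groups in $\mathscr G$ is in $\mathscr G$;
\item[(b)] if $\Lambda\lhd\Gamma$, $\Lambda\in\mathscr G$ and $\Gamma/\Lambda$ is a finitely generated free group, then $\Gamma\in\mathscr G$.
\end{enumerate}
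All countable free groups are in $\mathscr G$. Induction on the construction of the quotient shows that $\mathscr G$ is closed under extensions, and therefore under countable direct sums. The groups in $\mathscr G$ are exact \cite{kw}, so $A(\Gamma)$ is exact for infinite $\Gamma\in\mathscr G$.

\begin{lemma}\label{l.countable}
If $\Gamma\in\mathscr G$ acts on a nuclear algebra $B$, then $B\rtimes_r\Gamma$ has countable rank.
\end{lemma}

\begin{proof}
We use induction on the construction of $\Gamma$. For the trivial group the rank is at most $1$. In case (a), with $\Gamma=\bigcup\Gamma_n$, the conditional expectations onto $B\rtimes_r\Gamma_n$ converge pointwise to the identity. Each has finite rank over its range, and the ranks of these ranges have a countable bound.

In case (b), let $|g|$ be the word length of the image of $g$ in the free group $\Gamma/\Lambda$. For $t>0$ the function $e^{-t|g|}$ is positive definite \cite{haagerup79}. The multipliers
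$$
\Phi_t(bu_g)=e^{-t|g|}bu_g
$$
are therefore u.c.p., and they converge pointwise to the identity as $t\to0$.

Let $P_k$ be the multiplier given by the indicator function of $\{g:|g|=k\}$. On a tree, the indicator of the pairs at distance $k$ is a Schur multiplier of norm at most $2k+1$ \cite[\S12.3]{bo}. Hence $\|P_k\|_{\rm cb}\leq2k+1$, and $\Phi_t=\sum_ke^{-tk}P_k$ converges in the completely bounded norm.

Let $\mathbb E$ be the conditional expectation onto $B\rtimes_r\Lambda$. Then $P_k(a)=\sum_g\mathbb E(au_g^*)u_g$, where $g$ runs over representatives of the finitely many cosets of length $k$. So the partial sums of the series have finite rank over $B\rtimes_r\Lambda$, which has countable rank.
\end{proof}

\subsection{Raising the depth}

\begin{lemma}\label{l.rigidify}
Every $\Delta\in\mathscr G$ is contained in a group $\Gamma\in\mathscr G$ such that $\Delta\leq\Gamma$ has relative property (T).
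\end{lemma}

\begin{proof}
Let $L=\Delta*\langle z\rangle$, with $z$ of infinite order. The kernel of the retraction $L\to\Delta$ is free, so $L\in\mathscr G$. Let $\Delta$ act on $L$ by the automorphisms $\beta_h$ that fix $\Delta$ pointwise and satisfy $\beta_h(z)=zh$.

Embed $\Delta$ in a countable group $P$ with property (T). This is possible because infinite hyperbolic groups with property (T) are SQ-universal \cite{olshanskii}. Let $L'$ be the group of functions $f:P\to L$ that satisfy $f(ph)=\beta_h^{-1}(f(p))$ for $h\in\Delta$ and are supported on finitely many cosets $p\Delta$. Then $L'\cong\bigoplus_{P/\Delta}L$ is in $\mathscr G$, and $P$ acts on it by left translation. Identify $L$ with the functions supported on $\Delta$, by evaluation at $1$. The action of $P$ on $L'$ extends that of $\Delta$ on $L$, and we again denote it by $\beta$.

Choose a finitely generated free group $F$ mapping onto $P$, and let $\Gamma=L'\rtimes F$. Then $\Gamma\in\mathscr G$, and $\Gamma$ contains $\Delta$ as a subgroup of $L$.

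Let $u$ be a unitary representation of $\Gamma$, and let $\xi$ be a unit vector moved less than $\delta$ by $z$ and by a fixed basis of $F$. Conjugation by $u(F)$ on $N=u(L')''$ factors through $P$. Let $v$ be the canonical representation of $P$ on $L^2(N)$. For a basis element $s$ of $F$ we have $\|\omega_{u(s)\xi}-\omega_\xi\|\leq2\delta$. So the generators of $P$ move $\xi_+$ by at most $\sqrt{2\delta}$.

By property (T), $\|v_p\xi_+-\xi_+\|\leq\varepsilon$ for all $p\in P$, where $\varepsilon$ depends only on $\delta$ and tends to $0$ with it. Thus
$$
|\ip{u(\beta_p(z))\xi}{\xi}-\ip{u(z)\xi}{\xi}|\leq2\varepsilon\qquad(p\in P).
$$
Taking $p=h\in\Delta$ gives $\|u(zh)\xi-\xi\|^2\leq\delta^2+4\varepsilon$. Therefore $\|u(h)\xi-\xi\|\leq\delta+\sqrt{\delta^2+4\varepsilon}$ for all $h\in\Delta$.
\end{proof}

\begin{corollary}\label{c.depth}
For every $\alpha<\omega_1$, some group in $\mathscr G$ has depth $\geq\alpha$.
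\end{corollary}

\begin{proof}
Let $\Gamma_0=\Z$. For $\alpha>0$, obtain $\Gamma_\alpha$ by applying Lemma \ref{l.rigidify} to $\bigoplus_{\beta<\alpha}\Gamma_\beta$.
\end{proof}

\section{An expander argument}

This section proves Theorem \ref{t.exact}. Fix a mixing action $\Gamma\actson(X,\mu)$, and suppose that $x\mapsto\pi_x$ is a non-trivial Borel homomorphism to $\approx_A$. We use the notation of \S\ref{s.locate}, but omit the factor $\ell^2$. Thus $\mathcal H=L^2(X,H)$ and $D=L^\infty(X)$.

Let $\xi\in\mathcal H$ be the constant function whose value is a fixed unit vector $e\in H$, and put $\xi_g=U_g\xi$. Each $\xi_g(x)$ is a unit vector.

\begin{lemma}\label{l.spread}
For every $\varepsilon>0$ there is $m$ such that
$$
\frac1{|Y|}\sum_{h\in Y}\int|\ip{\zeta(x)}{\xi_h(x)}|\,d\mu(x)<\varepsilon
$$
whenever $Y\subseteq\Gamma$ is finite, $|Y|\geq m$, and $\zeta\in\mathcal H$ satisfies $\|\zeta(x)\|\leq1$ almost everywhere.
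\end{lemma}

\begin{proof}
For states $\varphi,\psi$ of $A$ let $t(\varphi,\psi)=1-\|\varphi-\psi\|^2/4$. This function is bounded and weak$^*$ upper semicontinuous. It vanishes on pairs of inequivalent pure states. For the states given by unit vectors $e_1,e_2$ in one irreducible representation, it equals $|\ip{e_1}{e_2}|^2$.

Put $\varphi_x=\ip{\pi_x(\cdot)e}{e}$ and $\kappa(g)=\int t(\varphi_x,\varphi_{gx})\,d\mu(x)$. In the representation $\pi_x$, the vector $\xi_g(x)$ gives the state $\varphi_{g^{-1}x}$. Hence
$$
\int|\ip{\xi_g(x)}{\xi_h(x)}|^2\,d\mu(x)=\kappa(h^{-1}g).
$$
By ergodicity and non-triviality, each $\approx_A$-class has null preimage. So $t(\varphi_x,\varphi_y)=0$ for $\mu\times\mu$-almost all $(x,y)$. By mixing, the law of $(\varphi_x,\varphi_{gx})$ converges weakly to the law of $(\varphi_x,\varphi_y)$ as $g\to\infty$. Upper semicontinuity gives $\kappa(g)\to0$.

Let $r_x$ be the average over $h\in Y$ of the projections onto $\C\xi_h(x)$. By Cauchy--Schwarz, the quantity in the statement is at most
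$$
\Big(\int\ip{r_x\zeta(x)}{\zeta(x)}\,d\mu\Big)^{1/2}
\leq\Big(\int\Tr(r_x^2)\,d\mu\Big)^{1/4}
=\Big(\frac1{|Y|^2}\sum_{g,h\in Y}\kappa(h^{-1}g)\Big)^{1/4}.
$$
Since $\kappa$ vanishes at infinity, this tends to $0$ as $|Y|\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t.exact}]
Let $S$ be a finite symmetric generating set whose Cayley graph, with edges $\{g,gs\}$, contains expanders $Y_m$ with $|Y_m|\to\infty$. There is a constant $C$ such that every family $(\eta_g)_{g\in\Gamma}$ in a Hilbert space satisfies the Poincar\'e inequality
\begin{equation}\label{eq.poincare}
\frac1{|Y_m|^2}\sum_{g,h\in Y_m}\|\eta_g-\eta_h\|^2\leq C\sup_{g\in\Gamma,\,s\in S}\|\eta_g-\eta_{gs}\|^2
\end{equation}
for all $m$. Fix $0<\delta<1/2$ with $4C\sqrt\delta\leq1$.

The vectors $\xi$ and $\xi_s$ give the same state on $N_A=L^\infty(X)$. By Lemma \ref{l.bures} there are contractions $w_s\in D\otimes A$, $s\in S$, with $|\ip{\Pi(w_s)\xi}{\xi_s}|>1-\delta$. By density we may take $w_s=\sum_ip_{s,i}\otimes a_{s,i}$, where $(p_{s,i})_i$ is a finite partition of $1$ into projections and the $a_{s,i}$ are contractions. Put
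$$
w_{g,s}=\sum_i(U_{gs}U_s^*U_g^*)(U_gp_{s,i}U_g^*)\otimes a_{s,i}.
$$
By \eqref{eq.proj} this is a contraction in $D\otimes A$, and
$$
\ip{\Pi(w_{g,s})\xi_g}{\xi_{gs}}=\ip{\Pi(w_s)\xi}{\xi_s}.
$$
Only the finitely many elements $a_{s,i}$ of $A$ occur in the $w_{g,s}$.

Since $A$ is exact and $D'$ is injective, the map $\pi:A\to D'$ is nuclear. Choose u.c.p.\ maps $\theta:A\to M_n(\C)$ and $\psi:M_n(\C)\to D'$ with $\|\psi\theta(a_{s,i})-\pi(a_{s,i})\|<\delta$ for all $s$ and $i$. As $D$ is abelian, $\Psi(d\otimes a)=d\,\psi\theta(a)$ defines a u.c.p.\ map on $D\otimes A$. It satisfies $\|\Psi(w_{g,s})-\Pi(w_{g,s})\|\leq\delta$.

Let $\Psi=V^*\hat\Pi(\cdot)V$ be a Stinespring dilation, and let $\eta_g=(V\xi_g)_+$ in the standard form of $\hat\Pi(D\otimes A)'$. Lemma \ref{l.bures} gives
$$
\|\eta_g-\eta_{gs}\|^2\leq2\sqrt{1-(1-2\delta)^2}\leq4\sqrt\delta.
$$
By \eqref{eq.poincare}, for every $m$,
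\begin{equation}\label{eq.half}
\frac1{|Y_m|^2}\sum_{g,h\in Y_m}\ip{\eta_g}{\eta_h}\geq\frac12.
\end{equation}

On the other hand, let $e_{ij}$ be the matrix units of $M_n(\C)$. For a contraction $w\in D\otimes A$ we have $\Psi(w)=\sum_{i,j}d_{ij}\psi(e_{ij})$, where the $d_{ij}\in D$ are contractions. The upper bound in Lemma \ref{l.bures} therefore gives
$$
\ip{\eta_g}{\eta_h}\leq\sum_{i,j=1}^n\int\big|\ip{(\psi(e_{ij})\xi_g)(x)}{\xi_h(x)}\big|\,d\mu(x).
$$
Each $\psi(e_{ij})$ is a decomposable contraction. So Lemma \ref{l.spread} shows that the left side of \eqref{eq.half} tends to $0$ as $m\to\infty$, a contradiction.
\end{proof}

\section{Inducing from a free subgroup}

We now prove Theorem \ref{t.functor}. Induction from a free subgroup need not preserve irreducibility or inequivalence. We modify the representation before inducing it, so that it can be recovered from an isotypic subspace. The analysis of intertwiners is in the style of Mackey \cite{mackey51}.

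\subsection{Making representations mixing}
Let $Q$ be the free group on $b,s_0,s_1,s_2,\dots$, and regard $\F_\infty$ as $\langle s_1,s_2,\dots\rangle$. Extend each representation $\pi$ of $\F_\infty$ to $Q$ by $\pi(b)=\pi(s_0)=1$. A representation is \emph{mixing} if its matrix coefficients vanish at infinity.

\begin{lemma}\label{l.mixing}
There is a mixing representation $\tau$ of $Q$ such that, for all representations $\pi,\pi'$ of $\F_\infty$, every intertwiner from $\tau\otimes\pi$ to $\tau\otimes\pi'$ has the form $1\otimes t$, where $t$ intertwines $\pi$ and $\pi'$.
\end{lemma}

\begin{proof}
Take a singular probability measure $m$ on $\T$ with $\hat m(n)\to0$, for instance a suitable Riesz product. Then $\sup_{n\neq0}|\hat m(n)|<1$. Put $\varphi(b^n)=\hat m(n)$ and $\varphi(s_i^n)=2^{-(i+1)|n|}$, and extend $\varphi$ multiplicatively over the syllables of reduced words. By Bo\.zejko's theorem on free products \cite{bozejko}, $\varphi$ is positive definite. It vanishes at infinity, so its GNS representation $(\tau,\Omega)$ is mixing.

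Let $H_b$ be the closed span of the vectors $\tau(b^n)\Omega$. For a non-empty reduced word $g$ that does not begin with $b^{\pm1}$, put $g^\circ=\tau(g)\Omega-\varphi(g)\Omega$. Multiplicativity gives $g^\circ\perp H_b$ and $\tau(b^n)g^\circ\perp g^\circ$ for $n\neq0$. So each $g^\circ$ has absolutely continuous spectral measure for $\tau(b)$. The $b$-translates of these vectors span $H_b^\perp$. It follows that $H_b$ is the singular spectral subspace of $\tau(b)$. Again by multiplicativity, the compression of $\tau(s_i)$ to $H_b$ is $\varphi(s_i)p_\Omega$, where $p_\Omega$ is the projection onto $\C\Omega$.

An intertwiner $T$ from $\tau\otimes\pi$ to $\tau\otimes\pi'$ intertwines the singular spectral projections of $b$. Hence it intertwines $p_\Omega\otimes\pi(s_i)$ with $p_\Omega\otimes\pi'(s_i)$ for each $i\geq0$. The case $i=0$ shows that $T(\Omega\otimes\zeta)=\Omega\otimes t\zeta$ for some operator $t$. The other cases show that $t$ intertwines $\pi$ and $\pi'$. Since $\Omega\otimes H_\pi$ is cyclic, $T=1\otimes t$.
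\end{proof}

\subsection{Two generic homomorphisms}
Fix a subgroup $F\leq\Gamma$ that is free on $a_1,a_2,\dots$, and write $F_m=\langle a_1,\dots,a_m\rangle$. Proper closed subgroups of $\SO(3)$ are virtually abelian. So every non-abelian free subgroup of $\SO(3)$ is dense, has trivial centralizer, and acts irreducibly on $\C^3$.

\begin{lemma}\label{l.rho}
There is an embedding $\rho:F\to\SO(3)$ with the following property. If $F'\leq F$ has finite index, $c\in\SO(3)$ and $c^{-1}\rho(F')c\subseteq\rho(F)$, then $c\in\rho(F)$.
\end{lemma}

\begin{proof}
We use the standard fact that, for a countable subgroup $L\leq\SO(3)$, a generic element of $\SO(3)$ generates together with $L$ the free product $L*\Z$. By Baire's theorem and Zariski density, it suffices to see that no word $c_1z^{n_1}\cdots c_kz^{n_k}$ with $c_i\in L\setminus\{1\}$ and $n_i\neq0$ vanishes identically for $z\in\PGL_2(\C)$. Choose a two-point subset of the projective line that is disjoint from its images under all the $c_i$. For $z$ a high power of a loxodromic element fixing these two points, the word is non-trivial by ping-pong.

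Put $L_0=\{1\}$. Recursively choose $\rho(a_n)$ generic over $L_{n-1}$ in this sense. Let $L_n$ be generated by $L_{n-1}$, by $\rho(a_n)$, and by all elements that conjugate some non-commuting pair from $\rho(F_n)$ into $\rho(F_n)$. Such an element is determined by the pair and its image, so $L_n$ is countable. For each $m$, the group generated by $L_m$ and the $\rho(a_n)$, $n>m$, is
$$
L_m*\langle\rho(a_{m+1})\rangle*\langle\rho(a_{m+2})\rangle*\cdots.
$$
In particular $\rho$ is injective. An element $c$ as in the statement lies in some $L_m$. Choose $k\geq1$ with $a_{m+1}^k\in F'$. Since $c^{-1}\rho(a_{m+1})^kc\in\rho(F)$, uniqueness of normal forms gives $c\in\rho(F_m)$.
\end{proof}

\begin{lemma}\label{l.q}
There is a surjective homomorphism $q:F\to Q$ with non-trivial kernel $R$ such that every finite $R$-orbit in $\Gamma/F$ is an $F$-orbit.
\end{lemma}

\begin{proof}
Identify the homomorphisms $F\to Q$ with the Baire space $Q^\N$. A generic one is surjective and not injective. For $y\in\Gamma/F$ and a finite set $Z\subsetneq Fy$, consider the open set of those $q$ whose kernel contains some $f$ with $fy\notin Z$. It suffices to show that each of these countably many sets is dense.

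Suppose $q$ is prescribed on $a_1,\dots,a_m$. After increasing $m$, we can find $w\in F_m$ with $wy\notin Z$. If $a_ny\notin Z$ for some $n>m$, set $q(a_n)=1$. Otherwise $a_ny=a_{n'}y$ for some distinct $n,n'>m$. In that case set $q(a_n)=1$ and $q(a_{n'})=q(w)$, and take $f=wa_{n'}^{-1}a_n$.
\end{proof}

\subsection{The isotypic subspace}
Let $K$ be the group of elements of $\Gamma$ that centralize a finite index subgroup of $F$. It is normalized by $F$ and meets $F$ trivially. Put $\Lambda=KF\cong K\rtimes F$. Extend $\rho$ and $q$ to $\Lambda$ by making them trivial on $K$. The letter $R$ still denotes the kernel of $q$ in $F$. We regard $\rho$ as a unitary representation on $\C^3$.

For a representation $u$ of $\Gamma$, let $M(u)$ be the largest $R$-invariant subspace on which $u|_R$ is a multiple of $\rho|_R$. For representations $\nu$ of $\Lambda$ and $\sigma$ of $Q$, put
$$
I(\nu,\sigma)=\Ind_\Lambda^\Gamma\big(\nu\otimes\rho\otimes(\sigma\circ q)\big).
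$$
Its space is a direct sum of blocks indexed by $\Gamma/\Lambda$. We identify the block of the trivial coset with $H_\nu\otimes\C^3\otimes H_\sigma$. The $F$-fixed subspace of $H_\nu$ is denoted $H_\nu^F$.

\begin{lemma}\label{l.isotypic}
There is an irreducible representation $\nu$ of $\Lambda$ with $H_\nu^F\neq0$ such that, for every mixing representation $\sigma$ of $Q$,
\begin{equation}\label{eq.iso}
M(I(\nu,\sigma))=H_\nu^F\otimes\C^3\otimes H_\sigma.
\end{equation}
\end{lemma}

\begin{proof}
The right side of \eqref{eq.iso} is contained in the left for any $\nu$ and $\sigma$.

\emph{Step 1.} We prove \eqref{eq.iso} when $\nu$ is the quasi-regular representation $\nu_0$ on $\ell^2(\Lambda/F)$ and $\sigma$ is trivial. Here $I(\nu_0,1)=\Ind_F^\Gamma\rho$.

Let $T$ be an $R$-intertwiner from $\rho$ to this representation, with components $T_y\in M_3(\C)$, $y\in\Gamma/F$. Their Hilbert--Schmidt norms are square summable and constant on $R$-orbits. So if $T_y\neq0$ and $y=gF$, then $Ry$ is finite. By Lemma \ref{l.q}, the stabilizer $F_y=F\cap gFg^{-1}$ has finite index in $F$.

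The operator $T_y$ intertwines the irreducible representations $\rho$ and $\rho(g^{-1}\cdot g)$ of the non-abelian free group $R\cap F_y$. Both take values in $\SO(3)$, so there is $c\in\SO(3)$ with
$$
\rho(g^{-1}fg)=c^{-1}\rho(f)c\qquad(f\in R\cap F_y).
$$
This identity extends to all $f\in F_y$. Indeed $R\cap F_y$ is normal in $F_y$, so both sides act in the same way by conjugation on the dense subgroup $c^{-1}\rho(R\cap F_y)c$. Lemma \ref{l.rho} gives $c=\rho(f_0)$ for some $f_0\in F$. Then $gf_0^{-1}$ centralizes $F_y$, and so $g\in\Lambda$.

Thus $T$ takes values in $\ell^2(\Lambda/F)\otimes\C^3$. In these coordinates each $T_y$ commutes with the image under $\rho$ of a finite index subgroup of $R$, so it is scalar. The scalars are constant on $R$-orbits. All $F$-orbits in $\Lambda/F$ are finite, so the $R$-orbits there are $F$-orbits. This proves Step 1.

\emph{Step 2.} Write $\nu_0=\int^\oplus\nu_t\,dt$ with each $\nu_t$ irreducible. Then $I(\nu_0,1)=\int^\oplus I(\nu_t,1)\,dt$. The fixed vectors of a countable group in a direct integral are computed fibrewise. The same therefore holds for $M(u)$, which is determined by the $R$-fixed vectors of $\bar\rho\otimes u$. So \eqref{eq.iso} holds for $(\nu_t,1)$ for almost every $t$. Since $\nu_0$ has a non-zero $F$-fixed vector, we can choose such a $\nu=\nu_t$ with $H_\nu^F\neq0$.

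\emph{Step 3.} Let $\sigma$ be mixing. The restriction of $I(\nu,\sigma)$ to $R$ is a direct sum over the $R$-orbits in $\Gamma/\Lambda$. As in Step 1, an infinite orbit contributes nothing to $M(I(\nu,\sigma))$. Consider a finite orbit $Rg\Lambda$, and let $R_g=R\cap g\Lambda g^{-1}$. Since $Q$ is torsion-free, $q(g^{-1}R_gg)$ is infinite or trivial.

If it is infinite, then some sequence in $R_g$ tends weakly to $0$ on the block of $g\Lambda$, because $\sigma$ is mixing. That block then has no non-zero finite-dimensional $R_g$-invariant subspace, and the orbit contributes nothing.

If it is trivial, then the summand belonging to the orbit is the corresponding summand of $I(\nu,1)|_R$, tensored with the trivial representation on $H_\sigma$. By Step 2 it contributes nothing unless $g\in\Lambda$. For $g\in\Lambda$ it contributes $H_\nu^F\otimes\C^3\otimes H_\sigma$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t.functor}]
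Take $\tau$ and $\nu$ from Lemmas \ref{l.mixing} and \ref{l.isotypic}, and put $\tilde\pi=I(\nu,\tau\otimes\pi)$. Once coset representatives are fixed, $\tilde\pi$ acts on $H_0\otimes H_\pi$, where $H_0=\ell^2(\Gamma/\Lambda)\otimes H_\nu\otimes\C^3\otimes H_\tau$, and it depends continuously on $\pi$. If $t$ intertwines $\pi$ and $\pi'$, then $1\otimes t$ intertwines $\tilde\pi$ and $\tilde\pi'$.

Conversely, let $T$ intertwine $\tilde\pi$ and $\tilde\pi'$. It intertwines the projections onto $M(\tilde\pi)$ and $M(\tilde\pi')$. Since $\tau\otimes\pi$ and $\tau\otimes\pi'$ are mixing, these spaces are given by \eqref{eq.iso}. The restriction $T_0:M(\tilde\pi)\to M(\tilde\pi')$ intertwines the compressions of all group elements.

Let $p$ be the projection onto $H_\nu^F$. An element $k\in K$ compresses to $p\nu(k)p\otimes1\otimes1$. Since $\nu$ is irreducible and $\Lambda=KF$, the operators $p\nu(k)p$ span a weakly dense subspace of $\mathcal B(H_\nu^F)$. The elements of $R$ act as $1\otimes\rho(\cdot)\otimes1$, and $\rho(R)$ spans $M_3(\C)$. Therefore $T_0=1\otimes1\otimes T_1$ for some operator $T_1$.

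Using the elements of $F$ and the surjectivity of $q$, we see that $T_1$ intertwines $\tau\otimes\pi$ and $\tau\otimes\pi'$. By Lemma \ref{l.mixing}, $T_1=1\otimes t$ for an intertwiner $t$ from $\pi$ to $\pi'$. Finally, the $K$-translates of $M(\tilde\pi)$ span the block of the trivial coset, so $M(\tilde\pi)$ is cyclic. Hence $T=1\otimes t$.
\end{proof}

\section{Non-smooth duals are not all bireducible}

\subsection{Exact algebras and groups}

\begin{proof}[Proof of Theorem \ref{t.intro3}]
Let $\Gamma$ be a group as in Theorem \ref{t.exact}. Its Bernoulli shift is $\approx_A$-ergodic, so the relation $E_\Gamma$ of Lemma \ref{l.host} satisfies $E_\Gamma\not\leq_B^\N\ \approx_A$. But $E_\Gamma\leq_BE_\infty$, and by Lemma \ref{l.host}, \eqref{eq.easy} and Theorem \ref{t.functor},
$$
E_\Gamma\ \leq_B^\N\ \approx_{A(\Gamma)}\ \leq_B\ \approx_{\F_\infty}\ \leq_B\ \approx_{\F_2}.
$$
So neither $E_\infty$ nor $\approx_{\F_2}$ has even a countable-to-1 Borel reduction to $\approx_A$.
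\end{proof}

\begin{proof}[Proof of Theorem \ref{t.intro1}]
The map in Theorem \ref{t.functor} preserves irreducibility, equivalence and inequivalence. Together with \eqref{eq.easy} this gives (1). If $\Lambda$ is amenable, then $C^*(\Lambda)$ is nuclear, so (2) follows from (1) and Theorem \ref{t.intro3}.
\end{proof}

Part (2) does not need Osajda's groups. By Theorem \ref{t.rank}(1), the Bernoulli shift of $\SL_3(\Z)$ already separates $\approx_{\F_2}$ from the dual of every nuclear algebra. For the same reason, the CAR algebra and $A(\SL_3(\Z))$ are an explicit pair answering Problem \ref{pr.dixmier}.

\subsection{An uncountable chain}

\begin{proof}[Proof of Theorem \ref{t.intro2}]
Let $A_0$ be the CAR algebra. We recursively choose infinite groups $\Gamma_\alpha\in\mathscr G$ for $0<\alpha<\omega_1$, and put
$$
B_\alpha=A_0\otimes\bigotimes_{0<\beta<\alpha}A(\Gamma_\beta),\qquad A_\alpha=B_\alpha\otimes A(\Gamma_\alpha).
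$$
These algebras are separable, simple and exact, because these properties pass to countable tensor products. By \eqref{eq.easy}, for $\beta<\alpha$ we have $\approx_{A_\beta}\leq_B\ \approx_{B_\alpha}\leq_B\ \approx_{A_\alpha}$.

To choose $\Gamma_\alpha$, note that $B_\alpha$ is a reduced crossed product of the CAR algebra by $\bigoplus_{0<\beta<\alpha}\Gamma_\beta\in\mathscr G$. By Lemma \ref{l.countable} it has rank $\leq\gamma$ for some $\gamma<\omega_1$. Using Corollary \ref{c.depth}, take $\Gamma_\alpha\in\mathscr G$ of depth $\geq\gamma+1$.

Theorem \ref{t.rank}(2) gives $E_{\Gamma_\alpha}\not\leq_B^\N\ \approx_{B_\alpha}$. Lemma \ref{l.host} and \eqref{eq.easy} give $E_{\Gamma_\alpha}\leq_B^\N\ \approx_{A_\alpha}$. Hence $\approx_{A_\alpha}\not\leq_B^\N\ \approx_{A_\beta}$ for all $\beta<\alpha$.
\end{proof}

\begin{remark}
Our arguments use the maps on representations in an essential way. They say nothing about abstract isomorphisms of the quotient $\sigma$-algebras that have no measurable lift. We also do not know whether there are simple algebras with incomparable duals. Finally, Corollary \ref{c.intro} leaves out the non-amenable groups that do not contain $\F_2$. By analogy with the results of \cite{et,gl} on von Neumann equivalence, we expect the following.
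\end{remark}

\begin{conjecture}
A countable group is amenable if and only if its dual is Borel reducible to the dual of the CAR algebra.
\end{conjecture}

\begin{thebibliography}{99}

\bibitem{ak} S. Adams and A. S. Kechris, \emph{Linear algebraic groups and countable Borel equivalence relations}, J. Amer. Math. Soc. \textbf{13} (2000).

\bibitem{as} R. J. Archbold and J. S. Spielberg, \emph{Topologically free actions and ideals in discrete $C^*$-dynamical systems}, Proc. Edinburgh Math. Soc. \textbf{37} (1994).

\bibitem{arveson} W. Arveson, \emph{Subalgebras of $C^*$-algebras}, Acta Math. \textbf{123} (1969).

\bibitem{bozejko} M. Bo\.zejko, \emph{Positive definite functions on the free group and the noncommutative Riesz product}, Boll. Un. Mat. Ital. A (6) \textbf{5} (1986).

\bibitem{bo} N. P. Brown and N. Ozawa, \emph{$C^*$-algebras and finite-dimensional approximations}, Grad. Stud. Math. 88, Amer. Math. Soc., 2008.

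\bibitem{bures} D. Bures, \emph{An extension of Kakutani's theorem on infinite product measures to the tensor product of semifinite $w^*$-algebras}, Trans. Amer. Math. Soc. \textbf{135} (1969).

\bibitem{cj} A. Connes and V. Jones, \emph{Property T for von Neumann algebras}, Bull. London Math. Soc. \textbf{17} (1985).

\bibitem{effros} E. G. Effros, \emph{Classifying the unclassifiables}, Contemp. Math. \textbf{449} (2008).

\bibitem{elliott} G. A. Elliott, \emph{The Mackey--Borel structure on the spectrum of an approximately finite-dimensional separable $C^*$-algebra}, Trans. Amer. Math. Soc. \textbf{233} (1977).

\bibitem{et} I. Epstein and A. T\"ornquist, \emph{The Borel complexity of von Neumann equivalence}, arXiv:1109.2351.

\bibitem{farah} I. Farah, \emph{A dichotomy for the Mackey Borel structure}, Proceedings of the 11th Asian Logic Conference, World Scientific, 2012.

\bibitem{gl} E. Gardella and M. Lupini, \emph{The complexity of conjugacy, orbit equivalence, and von Neumann equivalence of actions of nonamenable groups}, arXiv:1708.01327.

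\bibitem{glimm} J. Glimm, \emph{Type I $C^*$-algebras}, Ann. of Math. \textbf{73} (1961).

\bibitem{gromov} M. Gromov, \emph{Random walk in random groups}, Geom. Funct. Anal. \textbf{13} (2003).

\bibitem{haagerup75} U. Haagerup, \emph{The standard form of von Neumann algebras}, Math. Scand. \textbf{37} (1975).

\bibitem{haagerup79} U. Haagerup, \emph{An example of a non nuclear $C^*$-algebra, which has the metric approximation property}, Invent. Math. \textbf{50} (1979).

\bibitem{hjorth} G. Hjorth, \emph{Non-smooth infinite dimensional group representations}, notes, 1997.

\bibitem{ht} G. Hjorth and A. T\"ornquist, \emph{The conjugacy relation on unitary representations}, Math. Res. Lett. \textbf{19} (2012).

\bibitem{jolissaint} P. Jolissaint, \emph{On property (T) for pairs of topological groups}, Enseign. Math. \textbf{51} (2005).

\bibitem{klp} D. Kerr, H. Li and M. Pichot, \emph{Turbulence, representations, and trace-preserving actions}, Proc. London Math. Soc. \textbf{100} (2010).

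\bibitem{kw} E. Kirchberg and S. Wassermann, \emph{Permanence properties of $C^*$-exact groups}, Doc. Math. \textbf{4} (1999).

\bibitem{mackey51} G. W. Mackey, \emph{On induced representations of groups}, Amer. J. Math. \textbf{73} (1951).

\bibitem{mackey57} G. W. Mackey, \emph{Borel structure in groups and their duals}, Trans. Amer. Math. Soc. \textbf{85} (1957).

\bibitem{olshanskii} A. Yu. Ol'shanskii, \emph{SQ-universality of hyperbolic groups}, Sb. Math. \textbf{186} (1995).

\bibitem{osajda} D. Osajda, \emph{Small cancellation labellings of some infinite graphs and applications}, Acta Math. \textbf{225} (2020).

\bibitem{ozawa} N. Ozawa, \emph{Amenable actions and exactness for discrete groups}, C. R. Acad. Sci. Paris S\'er. I Math. \textbf{330} (2000).

\bibitem{popa} S. Popa, \emph{On a class of type $\mathrm{II}_1$ factors with Betti numbers invariants}, Ann. of Math. \textbf{163} (2006).

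\bibitem{thoma} E. Thoma, \emph{Eine Charakterisierung diskreter Gruppen vom Typ I}, Invent. Math. \textbf{6} (1968).

\bibitem{thomas} S. Thomas, \emph{A descriptive view of unitary group representations}, J. Eur. Math. Soc. \textbf{17} (2015).

\end{thebibliography}

\end{document}
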